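\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbf{Q}}\newcommand{\C}{\mathbf{C}}
\newcommand{\ca}{\mathcal{A}}\newcommand{\cb}{\mathcal{B}}\newcommand{\cc}{\mathcal{C}}
\newcommand{\cd}{\mathcal{D}}\newcommand{\ce}{\mathcal{E}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cg}{\mathcal{G}}\newcommand{\ci}{\mathcal{I}}\newcommand{\cj}{\mathcal{J}}
\newcommand{\cl}{\mathcal{L}}\newcommand{\cp}{\mathcal{P}}\newcommand{\cq}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}\newcommand{\ct}{\mathcal{T}}\newcommand{\cu}{\mathcal{U}}
\newcommand{\cw}{\mathcal{W}}\newcommand{\cx}{\mathcal{X}}
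\DeclareMathOperator{\per}{per}\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cone}{cone}\DeclareMathOperator{\im}{im}
\newcommand{\op}{\mathrm{op}}\newcommand{\eps}{\varepsilon}

\title{Smooth and proper dg algebras which are recollements of themselves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

\subsection{Motivation}

A recollement, in the sense of A.~A.~Beilinson, J.~Bernstein and P.~Deligne \cite{BBD}, presents a triangulated category as glued from two others. P.~Nicol\'as showed in his thesis \cite[section 5.4]{Nic} that, for a dg algebra $A$ over a field, the recollements of $\cd A$, the triangulated TTF triples on $\cd A$ and the homological epimorphisms out of $A$ amount to the same thing. Recollements are useful because one expects the two pieces to be smaller than the whole, so that one can argue by induction. Some finiteness is needed for this, as the ring $A=\prod_{\mathbf N}\C\cong A\times A$ shows. The natural hypothesis is that $A$ be smooth and proper. It covers complex finite dimensional algebras of finite global dimension, and smooth projective varieties.
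\medskip

\noindent\emph{Question 1:} If $A$ is a smooth and proper dg algebra, is every fully faithful dg functor $\per A\to\per A$ an equivalence?
\medskip

The image of such a functor is \emph{admissible}, that is, the middle term of a TTF triple on $\per A$. So a negative answer makes $\cd A$ a recollement of $\cd A$ itself and a non-zero category $\cd A'$. By additivity, $A'$ has no Hochschild homology.

A.~Kuznetsov \cite{Kuz} conjectured that smooth projective varieties have no non-zero admissible subcategories without Hochschild homology, and observed that chains of admissible subcategories would then terminate. Such subcategories do exist, even with trivial Grothendieck group. These \emph{phantoms} were found in \cite{GO,BBKS}. A.~I.~Efimov \cite{Efi} and J.~Krah \cite{Kra} found them inside categories with a full exceptional collection, and infinitely many inequivalent ones are now known on a single surface \cite{MXY}; see also \cite{LS}. None of these constructions answers Question~1. The chain condition, which is stronger than a positive answer to it in the geometric case, is recorded as a conjecture in \cite[Conjecture 2.35]{Pir}. More generally:
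\medskip

\noindent\emph{Question 2:} Which ordered sets occur among the TTF triples on $\per A$?
\medskip

We prove the following.

\begin{thmA}
There exists a smooth and proper dg algebra $T$ over $\C$, with $\per T\neq0$, such that $\per T\times\per T$ is equivalent to an admissible subcategory of $\per T$.
\end{thmA}

The algebra $T$ is a phantom. The phenomenon also occurs in categories glued from copies of the base field.

\begin{thmB}
There exists a smooth and proper dg algebra $A$ over $\C$ such that $\per A$ has a full exceptional collection and a fully faithful dg endofunctor which is not an equivalence. In particular, $\cd A$ is a recollement of $\cd A$ and a non-zero derived category.
\end{thmB}

Thus a full and a non-full exceptional collection in one category can have the same derived endomorphism algebra.

\begin{corC}
\begin{enumerate}[1)]
\item There exist two inequivalent smooth and proper dg categories, each of which is an admissible subcategory of the other.
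\item There exist a finite dimensional algebra $\Lambda$ of finite global dimension and a smooth projective variety $V$, both over $\C$, such that every countable ordered set embeds in the ordered set of admissible subcategories of $\per\Lambda$, and in that of $\cd^b(\operatorname{coh}V)$.
\end{enumerate}
\end{corC}

We do not know whether $A$ in Theorem B can be an ordinary algebra, nor whether $\per A$ can be the whole derived category of a variety.

\subsection{Outline of the paper}

We follow the strategy by which G.~Higman's universal group \cite{Hig} comes to contain its own square. We define a class of smooth and proper categories, closed under products, and construct one member which contains all the members (Theorem \ref{universal}). The class is defined by a bound $m$ on dimensions. The main difficulty is to keep the container within the same bound.

Section \ref{models} replaces complexes by combinatorial data of bounded local size. Section \ref{coefficients} defines the class. In section \ref{labels} we encode all such data in modules over one finite category, with an error in high degrees. In section \ref{truncation} we remove the high degrees. This is possible up to an obstruction in a Grothendieck group, and a phantom is used to cancel the obstruction. Section \ref{container} proves Theorem A and Corollary C, and section \ref{exceptional} proves Theorem B.

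The obstruction and the trading of cells in section \ref{truncation} are modelled on C.~T.~C.~Wall's finiteness theory \cite{Wal}. That an obstruction of this kind vanishes for phantoms is an idea of A.~I.~Efimov \cite{Efi}. The lifting of complexes along a localization in the sense of P.~M.~Cohn \cite{Coh} was studied by A.~Neeman and A.~Ranicki \cite{NR}.

\subsection{Notation}

A \emph{directed category} is a finite category whose endomorphisms are identities and in which no two distinct objects map to each other. A \emph{chain} of length $j$ is a sequence of $j$ composable non-identity morphisms, and the \emph{depth} is the maximal length of a chain. Finite posets are directed categories; we put ${\downarrow}x=\{y\mid y\le x\}$.

Let $\ce$ be directed. An \emph{$\ce$-module} is a covariant functor to finite dimensional vector spaces, over $\C$ unless it is said to be rational. We write $S_e$ and $P_e$ for the simple and the projective module at $e$. The dg category of bounded complexes of projective modules is $\per\ce$, or $\per_\Q\ce$ in the rational case. For a functor $f$, the derived adjoints of the restriction $f^*$ are $f_!$ and $f_*$.

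Let $\add\ce$ be the $\Q$-linear additive hull of $\ce$. A \emph{complex over $\ce$} is a bounded cochain complex $\Phi$ in $\add\ce$. The objects of $\ce$ occurring as summands of its terms are its \emph{cells}. A cell $x$ has a degree $|x|$ and a \emph{position} in $\ce$, and $c_{xy}$ denotes the component of the differential from $y$ to $x$. A module, or complex of modules, $H$ has a \emph{value} $H(\Phi)$, which is a complex of vector spaces. The contravariant functor $e\mapsto P_e$ takes $\Phi$ to an object $\Phi^\wedge$ of $\per_\Q\ce$, and $H(\Phi)=\Hom(\Phi^\wedge,H)$. We say that $\Phi$ \emph{resolves} any complex quasi-isomorphic to $\Phi^\wedge$.

The \emph{bar complex} is the complex over $\ce^{\op}\times\ce$ with a cell of degree $j$ at $(e_0,e_j)$ for each chain $e_0\to\dots\to e_j$. The value of $\Hom_\C(Y,Y')$ on it is $\RHom_\ce(Y,Y')$. Hence the global dimension of $\ce$ is at most its depth. A morphism of complexes is an \emph{$n$-equivalence} if its cone has no cohomology in degrees $<n$.

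Dg functors and bimodules are taken up to quasi-isomorphism. If $X$ is a bimodule between dg categories $\cd_1$ and $\cd_2$, the \emph{gluing} along $X$ has objects $(Y_1,Y_2,\xi)$, with $\xi$ a $0$-cocycle of $X(Y_1,Y_2)$, and morphism complexes
\[\fib\big(\cd_1(Y_1,Y_1')\oplus\cd_2(Y_2,Y_2')\to X(Y_1,Y_2')\big),\qquad(g_1,g_2)\mapsto\xi'g_1-g_2\xi.\]
We use two standard facts \cite[section 3]{Orl}. A gluing of smooth and proper categories along a bimodule whose values have finite dimensional cohomology is smooth and proper. A smooth and proper thick subcategory of a proper category is admissible.

\section{Combinatorial models}\label{models}

A \emph{sieve} is a full subcategory containing the source of every morphism whose target it contains.

\begin{lemma}\label{realization}
Let $\Phi$ be a complex over a directed category $\ce$, concentrated in degrees $[0,n]$, and put $s=n+2$. There exist a directed category $\cx$, a functor $p:\cx\to\ce$ and a sieve $\cx^\circ\subseteq\cx$ such that $\Phi^\wedge[s]\cong p_!\Q_{\cx^\circ}$. Here $\Q_{\cx^\circ}$ is the constant module on $\cx^\circ$ extended by zero.
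\end{lemma}
\begin{proof}
\emph{First step: there is a functor $F$ from $\ce$ to pointed finite posets, with maximal base points, whose reduced rational chain complex is isomorphic to $\Phi^\wedge[s]$ in the derived category.}

Start with the constant point and add the cells by increasing degree. All the values of $F$ will be $(s-1)$-connected. A cell of degree $i$ at $e$ is attached along a class in $\tilde H_{s+i-1}(F(e);\Q)$. Since $s+i-1\le2s-2$, the rational Hurewicz theorem shows that a non-zero multiple of this class is spherical. By simplicial approximation, the multiple is represented by a monotone map $g:O\to F(e)$, with $O$ the face poset of a triangulated sphere.

For each $\phi:e\to e'$ adjoin to $F(e')$ a copy of $O$ and a new element above this copy. Declare an element $o$ of the copy to be below $z\in F(e')$ if $F(\phi)g(o)\le z$. This is functorial in $e'$ and keeps the base point maximal. Up to homotopy it attaches a cone along each $F(\phi)g$. On chains we obtain the cone of the given multiple of the attaching map $P_e[s+i-1]\to\tilde C_*(F)$, and rescaling the map does not change its cone.

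\emph{Second step.} Let $\cx$ have objects $(e,z)$ with $z\in F(e)$, a morphism $(e,z)\to(e',z')$ being a $\phi:e\to e'$ with $F(\phi)z\le z'$. Let $\cx^\circ$ be the complement of the base points; it is a sieve. The functor $p/e\to F(e)$, $((e',z),\phi)\mapsto F(\phi)z$, is natural in $e$ and has an adjoint. Hence $p_!\Q\cong C_*(F)$, and $p_!\Q_{\cx^\circ}\cong\tilde C_*(F)$.
\end{proof}

\begin{corollary}\label{sparse}
Let $n\ge1$. Every complex over $\ce$ in degrees $[0,n]$ is homotopy equivalent to a complex in degrees $[0,n]$ which is \emph{sparse}, in the following sense:
\begin{enumerate}[1)]
\item each $c_{xy}$ is zero or, up to sign, a morphism of $\ce$;
\item for each $x$, at most $2n+3$ of the $c_{xy}$ are non-zero.
\end{enumerate}
\end{corollary}
\begin{proof}
The module $\Q_{\cx^\circ}$ has a projective resolution with a summand $P_{x_j}$ for each chain $x_0\to\dots\to x_j$ starting in $\cx^\circ$, and with the simplicial differential. Apply $p_!$ and shift by $s$. We get a chain complex $D$ homotopy equivalent to $\Phi^\wedge$. It satisfies 1), and it satisfies 2) in degrees $\le n$.

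Its reduction $\bar D$ modulo non-identity morphisms is a complex of vector spaces, based on the cells, with homology in $[0,n]$. Pass to the subcomplex spanned by the cells of degree $<n$ and by a set of $n$-cells forming a basis of a complement to the boundaries in $\bar D_n$. Then divide by the subcomplex spanned by the cells of negative degree and by a set of $0$-cells forming a basis of a complement to the cycles in $\bar D_0$. Both operations are quasi-isomorphisms on the reductions, hence homotopy equivalences by Nakayama's lemma.
\end{proof}

\begin{corollary}\label{embedding}
Every proper triangulated dg category over $\Q$ with a full exceptional collection embeds fully faithfully in $\per_\Q L$ for some directed category $L$.
\end{corollary}
\begin{proof}
By induction, the category is the gluing of $\per\Q$ and a full subcategory of some $\per_\Q\ce$ along $\RHom(\Phi^\wedge,?)$. After a shift we can apply Lemma \ref{realization} to $\Phi$. Let $\cx'$ be $\cx$ with a new object $\omega$ receiving exactly one morphism from each object of $\cx^\circ$. The sieve $\cx^\circ\cup\{\omega\}$ has a terminal object, so the constant module $E$ on it is exceptional in $\per_\Q\cx'$.

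Let $L$ be $\cx'\sqcup\ce$ with the additional morphisms $L(x,e)=\ce(px,e)$ for $x\in\cx$. Then $\per_\Q L$ is the gluing of $\per_\Q\cx'$ and $\per_\Q\ce$ along $\RHom(p_!(?|_\cx),?)$. Since $p_!(E|_\cx)=\Phi^\wedge[s]$, it contains the given category.
\end{proof}

\begin{lemma}\label{skeleton}
Let $\cj$ be a directed category and $m\ge2$. Let $\Pi$ be the poset of chains of length $\le m$ in $\cj$, ordered by the face relation, and let $f:\Pi\to\cj$ take a chain to its last object. For every $\cj$-module $Z$, rational or complex:
\begin{enumerate}[1)]
\item the fibre of $f_!f^*Z\to Z$ has cohomology only in degrees $\le-m$;
\item the cone of $Z\to f_*f^*Z$ has cohomology only in degrees $\ge m$.
\end{enumerate}
The same holds for $f^{\op}$. Moreover, a functor on $\Pi$ which inverts the morphisms lying over identities factors through $f$ up to isomorphism.
\end{lemma}
\begin{proof}
Let $Z_j$ be $f_!f^*Z$ computed with the chains of length $\le j$. For large $j$ all chains occur. Then the fibre $f^{-1}(i)$ is reflective in $f/i$, hence cofinal, and it has an initial object. So $Z_j\cong Z$.

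The cone of $Z_{j-1}\to Z_j$ is a sum over the chains $\sigma=(i_0\to\dots\to i_j)$. The summand for $\sigma$ is $P_{i_j}$ tensored with the total cofibre of $f^*Z$ on the cube of faces of $\sigma$. In this cube each non-empty face omitting $i_0$ cancels against its union with $i_0$, which leaves $Z(i_0)[j]$. This proves 1).

It follows that $\RHom_\cj(Z',Z)\to\RHom_\Pi(f^*Z',f^*Z)$ is an $m$-equivalence for every module $Z'$. Taking $Z'$ projective gives 2). Duality gives the statements for $f^{\op}$.

Finally, let $F$ be a functor as in the statement. Send $\phi:i\to i'$ to $F(i'\le\phi)^{-1}F(i\le\phi)$. The chains of length two show that this is a functor on $\cj$, and the morphisms $F(f\sigma\le\sigma)$ give the isomorphism.
\end{proof}

\section{Phantom coefficients}\label{coefficients}

J.~Krah proved \cite[Theorem 1.1]{Kra} that the blow-up of $\mathbf P^2_\C$ in ten general points carries a non-full exceptional collection of $13$ line bundles. It also has a full one of length $13$. Rational points are Zariski dense, so we may choose the ten points rational; the surface and both collections are then defined over $\Q$. The orthogonal of the first collection is non-zero and has trivial Grothendieck group. By Corollary \ref{embedding} we can fix:
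\begin{enumerate}[1)]
\item a directed category $L$;
\item a non-zero admissible subcategory $\cp_\Q\subseteq\per_\Q L$ with $K_0(\cp_\Q)=0$.
\end{enumerate}
Let $\cp\subseteq\per L$ be its extension to $\C$.

Let $\cl$ be the directed category obtained from $L^{\op}\times L$ by adding an object $\infty$ with $\cl(\infty,(u,v))=L(u,v)$. Two objects $p,p'$ of $\per L$ define a complex of $\cl$-modules $h(p,p')$ by
\[h(p,p')(\infty)=\Hom_L(p,p'),\qquad h(p,p')(u,v)=\Hom_\C(p(u),p'(v)),\]
where $\phi\in L(u,v)$ acts by $g\mapsto p'(\phi)g_u$.

\begin{definition}
A complex $G$ over $\cl$ is \emph{null} if $h(p,p')(G)$ is acyclic for all $p,p'\in\cp$.
\end{definition}

\begin{lemma}\label{null}
For each object $\ell$ of $\cl$ there is a null complex $G_\ell$ with $[G_\ell]=[\ell]$ in $K_0(\add\cl)$.
\end{lemma}
\begin{proof}
Null complexes are closed under sums and shifts, so it suffices to show that their classes generate. If $G'$ resolves an object of ${}^\perp\cp_\Q$, then $u\boxtimes G'$ is null for each $u\in L^{\op}$. As $K_0({}^\perp\cp_\Q)=K_0(\per_\Q L)$, we obtain all the classes $[(u,v)]$. The bar complex of $L$, augmented by a cell at $\infty$, is null too, because $\Hom_L(p,p')\to\RHom_L(p,p')$ is a quasi-isomorphism. This gives $[\infty]$.
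\end{proof}

This lemma is the only place where we use $K_0(\cp_\Q)=0$. After even shifts of the $G_\ell$, we \emph{fix an odd integer $m\ge3$ such that every $G_\ell$ lies in degrees $[0,m]$}.

For a finite poset $\Pi$, let $\cp^\Pi$ be the full subcategory of $\per(\Pi\times L)$ formed by the $Y$ with $Y(a)\in\cp$ for all $a\in\Pi$. It is the triangulated hull of $\per\Pi\otimes\cp$.

\begin{definition}
A \emph{datum} $\tau=(\Pi_1,\Pi_2,\Phi)$ consists of two finite posets and a complex $\Phi$ over $\Pi_1^{\op}\times\Pi_2\times\cl$. For $Y_i\in\cp^{\Pi_i}$, let $X_\Phi(Y_1,Y_2)$ be the value on $\Phi$ of
\[(a,b,\ell)\mapsto h(Y_1(a),Y_2(b))(\ell).\]
We write $\cb(\tau)$ for the gluing of $\cp^{\Pi_1}$ and $\cp^{\Pi_2}$ along $X_\Phi$. The datum is \emph{bounded} if:
\begin{enumerate}[1)]
\item $\Pi_1$ and $\Pi_2$ have depth at most $m+1$;
\item every set ${\downarrow}a$ in them has at most $2^{m+2}$ elements;
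\item $\Phi$ lies in degrees $[0,m]$.
\end{enumerate}
\end{definition}

The category $\cb(\tau)$ is glued from copies of $\cp$, so it is smooth and proper. Notice that neither the size of the posets nor the number of cells is bounded.

\begin{theorem}\label{universal}
There exists a bounded datum $\upsilon$ such that, for every bounded datum $\tau$, there is a fully faithful dg functor $\cb(\tau)\to\cb(\upsilon)$.
\end{theorem}

The proof occupies the next three sections.

\section{Labels and patterns}\label{labels}

Let $\mu$ be the group of complex roots of unity of $2$-power order.

\begin{lemma}\label{mechanism}
There exist a directed category $\cF$, an object $o$ of $\cF$, a set $\Sigma_0$ of morphisms of $\add\cF$, and $\cF$-modules $V_\zeta$, $\zeta\in\mu$, with values in Hermitian spaces, such that:
\begin{enumerate}[1)]
\item $V_\zeta(o)=\C$ and $\REnd(V_\zeta)=\C$;
\item $\Hom(V_\zeta,V_{\zeta'})=0$ for $\zeta\neq\zeta'$;
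\item every $V_\zeta$ inverts $\Sigma_0$, and there is a contravariant additive functor $\add\cF\to(\add\cF)[\Sigma_0^{-1}]$, fixing the objects, which takes each morphism to one acting in every $V_\zeta$ as its adjoint;
\item $V_\zeta$ is defined over $\Q(\zeta)$, and its conjugate under a Galois automorphism $\sigma$ is $V_{\sigma\zeta}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $O$ and $O'$ be the face posets of the boundaries of a triangle and of a hexagon, and let $q_1,q_2:O'\to O$ be monotone maps of degrees $1$ and $2$. Let $\cF$ be the directed category whose modules consist of a vector space $A$, two $O$-modules $B$ and $C$, an $O'$-module $D$ and morphisms
\begin{equation}\label{two}
A\oplus q_1^*B\longrightarrow D\longleftarrow q_2^*B\oplus q_1^*C.
\end{equation}
Here $A$ is regarded as a constant module. Thus the objects of $\cF$ are those of $\{o\}\sqcup O\sqcup O\sqcup O'$.

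For $\zeta\in\mu$, let $E(\zeta)$ be the unitary local system of rank one on $O$ with monodromy $\zeta$. If $\zeta$ has order $2^n$, put $\zeta_i=\zeta^{2^{n-i}}$ and define $V_\zeta$ by
\[A=\C,\qquad B=\bigoplus_{i=1}^nE(\zeta_i),\qquad C=E(\zeta),\qquad D=\bigoplus_{i=0}^nq_1^*E(\zeta_i).\]
Write $B_i$ and $D_i$ for the summands. Since $q_2^*B_i\cong D_{i-1}$, we can take both arrows in \eqref{two} to be unitary isomorphisms. All non-zero matrix entries can be taken to be powers of $\zeta$, with exponents depending only on $n$. This gives 4).

1) As the arrows in \eqref{two} are invertible, $\REnd(V_\zeta)$ is the fibre of the difference map
\[\REnd A\oplus\REnd B\oplus\REnd C\to\REnd D.\]
Distinct local systems of rank one on a circle are orthogonal. So on $H^0$ and on $H^1$ this map is, respectively,
\begin{align*}
(a,b_1,\dots,b_n,c)&\mapsto(a-b_1,\,b_1-b_2,\dots,b_{n-1}-b_n,\,b_n-c),\\
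(b_1,\dots,b_n,c)&\mapsto(-2b_1,\,b_1-2b_2,\dots,b_{n-1}-2b_n,\,b_n-c).
\end{align*}
(For $n=0$ read $a-c$ and $-c$.) The first map is onto with a one-dimensional kernel, and the second is bijective.

2) Let $r$ be the largest index with $\zeta_r=\zeta'_r$. A morphism acts by scalars between summands with equal monodromy. It kills $C$, and it kills $B_{r+1}$ if $r<n$. Hence it kills $D_r$. For $1\le i\le r$ its scalars on $D_i$, $B_i$ and $D_{i-1}$ coincide, as do those on $D_0$ and $A$. So it vanishes.

3) Let $\Sigma_0$ consist of the morphisms of the three circles and, for each $w\in O'$, of the two row matrices giving \eqref{two} at $w$. Send each of them to its inverse. The defining relations of $\cF$ are those of the circles and the naturality of the rows in $w$, and inversion preserves them. Each element of $\Sigma_0$ acts unitarily in $V_\zeta$, which proves 3).
\end{proof}

Put $\cg=\cF^{m+3}$, with base object $(o,\dots,o)$, and let $W_\zeta=V_\zeta^{\boxtimes(m+3)}$. By the K\"unneth formula,
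\begin{equation}\label{orth}
\REnd(W_\zeta)=\C,\qquad H^j\RHom(W_\zeta,W_{\zeta'})=0\quad\text{for }\zeta\ne\zeta',\ j<m+3.
\end{equation}

Let $(\Pi_1,\Pi_2,\Phi)$ be a bounded datum with $\Phi$ sparse. Let $\Xi$ be its set of cells, and let $(a(x),b(x),\ell(x))$ be the position of $x$. A non-zero $c_{xy}$ is, up to sign, a morphism of $\cl$, and it forces $a(x)\le a(y)$ and $b(y)\le b(x)$. Order the set $\Gamma=\Pi_1\sqcup\Pi_2\sqcup\Xi$ by adding to the orders of $\Pi_1$ and $\Pi_2$ the relations
\[a(x)<x,\qquad b(x)<x,\qquad y<x\ \text{ if }c_{xy}\neq0.\]
The subsets $\Gamma_1=\Pi_1$ and $\Gamma_2=\Pi_2\cup\Xi$ are convex. Let $\Gamma^+$ be their disjoint union as posets. Let $\Phi^+$ be the complex over $\Gamma_1^{\op}\times\Gamma_2\times\cl$ with the cells and coefficients of $\Phi$, but with $x$ placed at $(a(x),x,\ell(x))$. Let $r:\Gamma_2\to\Pi_2$ be the retraction with $r(x)=b(x)$ for $x\in\Xi$.

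\begin{lemma}\label{cylinder}
The functor $(Y_1,Y_2,\xi)\mapsto(Y_1,r^*Y_2,\xi)$ embeds $\cb(\Pi_1,\Pi_2,\Phi)$ fully faithfully in $\cb(\Gamma_1,\Gamma_2,\Phi^+)$. The global dimension of $\Gamma^+$ is at most $m+1$.
\end{lemma}
\begin{proof}
The map $r$ is right adjoint to the inclusion $i$, so $r^*=i_!$ is fully faithful. Also $X_{\Phi^+}(Y_1,r^*Y_2)=X_\Phi(Y_1,Y_2)$. This proves the first assertion.

For a $\Gamma_2$-module $Y$, the module $i_!i^*Y$ has projective dimension at most $m+1$. The cone of $i_!i^*Y\to Y$ has cohomology in degrees $-1$ and $0$, supported on $\Xi$. This subset is closed upwards and has depth at most $m$. Hence $Y$ has projective dimension at most $m+1$. Finally, $\Gamma_1$ has depth at most $m+1$.
\end{proof}

\begin{definition}
A \emph{pattern} is a bounded datum with sparse $\Phi$, together with an auxiliary total order on $\Gamma$ and a labelling $\lambda:\Gamma\to\mu$ which is injective on each of $\Pi_1$, $\Pi_2$ and $\Xi$. The \emph{type} of $x\in\Gamma$ is the isomorphism class of ${\downarrow}x$, endowed with its two orders, its partition into three parts, and the values $|y|$, $a(y)$, $\ell(y)$, $c_{yz}$ for its cells. The labels are not part of the type.
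\end{definition}

The size of ${\downarrow}x$ is bounded in terms of $m$. Hence all patterns together have only finitely many types, and these have no automorphisms. They form a directed category $\ct$, in which a morphism $t'\to t$ is an isomorphism of $t'$ onto a subset ${\downarrow}y$ of $t$. If $x$ has type $t$, the morphisms $\phi$ into $t$ correspond bijectively to the elements $\phi^*x\le x$.

For $\phi:t'\to t$, let $\phi_*:\cg^{t'}\to\cg^t$ fill the new coordinates with the base object. Let $\ci$ be the directed category with objects $(t,g)$, $g\in\cg^t$, in which a morphism $(t',g')\to(t,g)$ is a pair $(\phi:t'\to t,\ \phi_*g'\to g)$. An $\ci$-module $Z$ is a family of $\cg^t$-modules $Z_t$ with compatible morphisms $Z_{t'}\to Z_t|_\phi$, where $|_\phi$ denotes restriction along $\phi_*$. \emph{The category $\ci$ does not depend on the pattern.}

Given a pattern and a $\Gamma_i$-module $Y$, extended by zero to $\Gamma$, put
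\[W_x=\mathop{\boxtimes}_{y\le x}W_{\lambda(y)},\qquad\widehat Y_t=\bigoplus_{x\text{ of type }t}Y(x)\otimes W_x.\]
Since $W_x|_\phi=W_{\phi^*x}$, the maps $Y(\phi^*x)\to Y(x)$ make $\widehat Y$ an $\ci$-module. The functor $Y\mapsto\widehat Y$ is exact.

\begin{proposition}\label{simulation}
There is a complex $\Theta$ over $\ci^{\op}\times\ci\times\cl$, in non-negative degrees, such that for every pattern:
\begin{enumerate}[1)]
\item for $\Gamma_i$-modules $Y$ and $Y'$, the map $\RHom_{\Gamma_i}(Y,Y')\to\RHom_\ci(\widehat Y,\widehat Y')$ is an $(m+3)$-equivalence;
\item for modules $Y$, $Y'$, $K$ over $\Gamma_1$, $\Gamma_2$, $\cl$ there is a natural $(m+3)$-equivalence
\[(\Hom_\C(Y,Y')\otimes K)(\Phi^+)\to(\Hom_\C(\widehat Y,\widehat Y')\otimes K)(\Theta).\]
\end{enumerate}
\end{proposition}
\begin{proof}
Distinct elements of the same type have distinct labels. So \eqref{orth} shows that, for $\phi:t'\to t$, the inclusion
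\begin{equation}\label{key}
\bigoplus_{x\text{ of type }t}\Hom_\C(Y(\phi^*x),Y'(x))\longrightarrow\RHom_{\cg^{t'}}(\widehat Y_{t'},\widehat Y'_t|_\phi)
\end{equation}
is an $(m+3)$-equivalence.

1) Induction along $\phi_*$ is exact, being an external product with a projective module. Hence the bar resolution relative to the fibres of $\ci\to\ct$ presents $\RHom_\ci(\widehat Y,\widehat Y')$ as the total complex of the
\[\prod_{t_0\to\dots\to t_j}\RHom_{\cg^{t_0}}(\widehat Y_{t_0},\widehat Y'_{t_j}|_\phi),\qquad j\ge0,\]
where $\phi$ is the composite of the chain. A chain of types and an element of type $t_j$ amount to a chain in $\Gamma$. So the left sides of \eqref{key} assemble into the bar complex computing $\RHom_{\Gamma_i}(Y,Y')$. Their inclusion is the map induced by the functor, as one sees by mapping the relative bar resolution of $\widehat Y$ to the image of the bar resolution of $Y$.

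2) Let $t$ be the type of a cell $x$, and let $\alpha:\bar t\to t$ correspond to $a(x)\le x$. For each chain $g_0\to\dots\to g_j$ in $\cg^{\bar t}$, give $\Theta$ a cell of degree $|x|+j$ at
\[\big((\bar t,g_0),\,(t,\alpha_*g_j),\,\ell(x)\big).\]
The differential has two parts. The first is the bar differential of $\cg^{\bar t}$, with the sign $(-1)^{|x|}$. For the second, let $y\in t$ have $c_{xy}\ne0$ and correspond to $\phi:t'\to t$. The relation $a(x)\le a(y)$ gives $\beta:\bar t\to\bar t'$. Map the cell $(t',\beta_*g_\bullet)$ to the cell $(t,g_\bullet)$ by $(\beta,\phi,c_{xy})$, and sum over $y$. The two parts anticommute, and the second has square zero because $\sum_yc_{xy}c_{yz}=0$ for each $z\in t$.

The cells belonging to $t$ have the value $\RHom_{\cg^{\bar t}}(\widehat Y_{\bar t},\widehat Y'_t|_\alpha)\otimes K(\ell(x))[-|x|]$. The left sides of \eqref{key} form the subcomplex
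\[\bigoplus_{x\in\Xi}\Hom_\C(Y(a(x)),Y'(x))\otimes K(\ell(x))[-|x|],\]
and its differential is that of $\Phi^+$.
\end{proof}

\section{Truncation}\label{truncation}

Put $\cj=\ci\sqcup\ci$. We regard $Y\mapsto\widehat Y$ as a functor from $\Gamma^+$-modules to $\cj$-modules, using one copy of $\ci$ for each $\Gamma_i$. Accordingly, $\Theta$ is a complex over $\cj^{\op}\times\cj\times\cl$. From now on $f:\Pi\to\cj$ is as in Lemma \ref{skeleton}, and $MY=f^*\widehat Y$. The poset $\Pi$ has depth at most $m$, and each ${\downarrow}v$ has fewer than $2^{m+1}$ elements.

\begin{definition}
A \emph{point} consists of a pattern, two simple $\Gamma^+$-modules $Y$, $Y'$ and a simple $\cl$-module $K$. It gives the module $\Hom_\C(\widehat Y,\widehat Y')\otimes K$ over $\cj^{\op}\times\cj\times\cl$, with values in Hermitian spaces. Objects, morphisms and complexes of
\[\ca=\add(\Pi^{\op}\times\Pi\times\cl)\]
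therefore have values at points. Let $\Sigma$ be the set of morphisms of $\ca$ which are invertible at all points, and let $\cR=\ca[\Sigma^{-1}]$ be the universal additive localization. Let $\cq$ be the idempotent completion \cite{BS} of the Verdier quotient of the bounded homotopy category of $\ca$ by the complexes which are acyclic at all points.
\end{definition}

There is a canonical functor $\cR\to\cq$, and evaluation at points extends to both categories. We stress that they are $\Q$-linear and do not depend on a pattern. By the last assertion of Lemma \ref{skeleton}, the functor $\ca\to\cR$ factors up to isomorphism through $\add(\cj^{\op}\times\cj\times\cl)$. The isomorphism is the identity at all points.

\begin{lemma}\label{dagger}
\begin{enumerate}[1)]
\item Every morphism of $\cR$ has the form $us^{-1}v$, with $u,v$ in $\ca$ and $s\in\Sigma$. If it is invertible at all points, then it is invertible.
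\item There is a contravariant additive endofunctor $g\mapsto g^\dagger$ of $\cR$, fixing the objects, such that $g^\dagger$ is adjoint to $g$ at all points.
\end{enumerate}
\end{lemma}
\begin{proof}
1) Since $\Sigma$ contains the triangular matrices with diagonal entries in $\Sigma$, morphisms of this form are closed under sums and compositions. If $us^{-1}v$ is invertible at all points, then $\left(\begin{smallmatrix}s&-v\\u&0\end{smallmatrix}\right)$ belongs to $\Sigma$, and $us^{-1}v$ is its Schur complement.

2) Consider the morphisms of $\cj^{\op}\times\cj\times\cl$ which change one of the two types or the object of $\cl$. They span an ideal and vanish at all points. Send them to zero. The remaining morphisms form products of copies of $\cF$ and $\cF^{\op}$. In each variable, $\Sigma_0$ becomes invertible in $\cR$ by 1), so we can apply Lemma \ref{mechanism}.3) in each variable. This defines $g^\dagger$ for $g$ in $\ca$. By 1) it is invertible when $g\in\Sigma$, so the functor extends to $\cR$.
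\end{proof}

\begin{lemma}\label{hodge}
Let $g,g'$ be morphisms of $\cR$ with $g'g=0$ and such that $\ker g'=\im g$ at all points. Then both are \emph{regular}: $g=gg^+g$ and $g'=g'g'^+g'$ for suitable morphisms $g^+$, $g'^+$ of $\cR$.
\end{lemma}
\begin{proof}
The Laplacian $\Delta=gg^\dagger+g'^\dagger g'$ is positive definite at all points, hence invertible. Both products of its two summands vanish, so they commute with $\Delta$. We have $\Delta g=gg^\dagger g$ and $g'\Delta=g'g'^\dagger g'$. Take $g^+=g^\dagger\Delta^{-1}$ and $g'^+=\Delta^{-1}g'^\dagger$.
\end{proof}

\begin{lemma}\label{trading}
Let $\Omega$ be a bounded complex in $\ca$ whose values at points have cohomology only in degrees $[0,m]$. Then $\Omega$ is isomorphic in $\cq$ to a complex $\Phi$ in degrees $[0,m]$. Given a morphism in $\cq$ from $\Omega$ to an object of $\ca$ placed in degree $0$, we can arrange that it becomes a cochain map on $\Phi$.
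\end{lemma}
\begin{proof}
Writing the given morphism as a fraction, we may assume that it is a cochain map on $\Omega$.

Suppose that the top degree $e$ of $\Omega$ exceeds $m$. Then $d:\Omega^{e-1}\to\Omega^e$ is onto at all points, so $dd^\dagger$ is invertible. Write $d^\dagger=us^{-1}v$ with $s:O\to O'$. The complex
\[\begin{pmatrix}s&-v\\du&0\end{pmatrix}:O\oplus\Omega^e\longrightarrow O'\oplus\Omega^e,\]
placed in degrees $e-1$ and $e$, is acyclic at all points. It maps to $\Omega$ by $(u,0)$ and $(0,1)$. In the cone of this map, cancel the identity of $\Omega^e$. The result is isomorphic to $\Omega$ in $\cq$ and has top degree less than $e$. It agrees with $\Omega$ in degrees below $e-2$, and $e-2\ge2$, so the cochain map survives.

If the bottom degree $e$ is negative, the dual construction gives a complex which maps to $\Omega$, has bottom degree greater than $e$, and agrees with $\Omega$ in degrees above $e+2$. Repeat these two operations.
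\end{proof}

We write $\sigma^{<m}\Psi$ for the quotient of $\Psi$ formed by the terms of degree less than $m$.

\begin{proposition}\label{cut}
Let $\Psi$ be a bounded complex in $\ca$, in non-negative degrees. Let $\eps$ be an idempotent endomorphism of $\Psi^m$ in $\cR$ whose image, at all points, contains the space $B^m$ of coboundaries. Then the projection factors in $\cq$ as $\Psi\to\Psi_\eps\to\sigma^{<m}\Psi$ in such a way that:
\begin{enumerate}[1)]
\item at all points, $\Psi_\eps$ has no cohomology above degree $m$, the first morphism is bijective on $H^j$ for $j<m$, and on $H^m$ it is the map $H^m\Psi\to\im\eps/B^m$ induced by $\eps$;
\item there is a complex $\Phi$ in degrees $[0,m]$ with $\Phi\cong\Psi_\eps\oplus\Omega$ in $\cq$, where $\Omega$ is a direct summand of a finite sum of complexes $O\boxtimes G$ with $O\in\add(\Pi^{\op}\times\Pi)$ and $G$ null.
\end{enumerate}
Given a cochain map from $\sigma^{<m}\Psi$ to an object of $\ca$ in degree $0$, we can arrange that it induces a cochain map on $\Phi$.
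\end{proposition}
\begin{proof}
Write $\Psi^m=\bigoplus_\ell O_\ell\boxtimes\ell$. Let $\cR_0$ be defined like $\cR$, but without the factor $\cl$. Since $\cl$ is directed, taking the diagonal block at $\ell$ is a functor $\cR\to\cR_0$. It sends $\eps$ to an idempotent $\eps_\ell$ of $O_\ell$. This acts on the triangle functor $G\mapsto O_\ell\boxtimes G$, from complexes over $\cl$ to $\cq$. Its image is a triangle functor $F_\ell$. The idempotents $\eps$ and $\bigoplus_\ell\eps_\ell\boxtimes1$ agree at all points.

Define $\Psi_\eps$ as the fibre of the composition
\[\sigma^{<m}\Psi\xrightarrow{\ d\ }\Psi^m[1-m]\longrightarrow\bigoplus_\ell F_\ell(\ell)[1-m].\]
The fibre of the first arrow is $\sigma^{\le m}\Psi$, so a morphism of triangles gives $\Psi\to\sigma^{\le m}\Psi\to\Psi_\eps$. The long exact sequences give 1).

Put $\Omega=\bigoplus_\ell F_\ell(G_\ell)$. Since $m$ is odd, Lemma \ref{null} gives $[\Psi_\eps\oplus\Omega]=[\sigma^{<m}\Psi]$ in $K_0(\cq)$. By R.~W.~Thomason's theorem \cite[Theorem 2.1]{Tho}, an object of an essentially small triangulated category belongs to a dense triangulated subcategory as soon as its class comes from that subcategory. So $\Psi_\eps\oplus\Omega$ is isomorphic to a bounded complex in $\ca$. Its values at points have cohomology in $[0,m]$, by 1) and the choice of $m$. Now apply Lemma \ref{trading}.
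\end{proof}

\section{The universal datum}\label{container}

For a pattern, we also write $M$ for the induced functor $\cp^{\Gamma^+}\to\cp^\Pi$.

\begin{proposition}\label{main}
There exist complexes $\Phi_1,\Phi_2$ over $\Pi^{\op}\times\Pi\times\cl$ in degrees $[0,m]$, and cochain maps $\eta_v:\Phi_1\to(v,v,\infty)$ for $v\in\Pi$, such that for every pattern:
\begin{enumerate}[1)]
\item there is a fully faithful functor $\cp^{\Gamma^+}\to\cb(\Pi,\Pi,\Phi_1)$ of the form $Y\mapsto(MY,MY,\rho_Y)$, and $\eta_v(\rho_Y)$ is homotopic to the identity of $MY(v)$;
\item there is an isomorphism $X_{\Phi_2}(MY,MY')\cong X_{\Phi^+}(Y|_{\Gamma_1},Y'|_{\Gamma_2})$ of bimodules over $\cp^{\Gamma^+}$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{First step: objects of $\cq$ define bimodules.} Fix a pattern. Let $\cc$ be the dg category with the objects of $\per\Gamma^+$ and with $\cc(Y,Y')=\RHom_\Pi(MY,MY')$. A bounded complex $\Psi$ in $\ca$ gives the dg module
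\[X_\Psi(Y,Y';K)=(\Hom_\C(MY,MY')\otimes K)(\Psi)\]
over $\cc^{\op}\otimes\cc\otimes\per\cl$. Simple modules generate, so this module is acyclic when $\Psi$ is acyclic at all points. Therefore $\Psi\mapsto X_\Psi$ extends to a triangle functor from $\cq$ to the derived category of these modules.

Substituting $K=h(p,p')$ gives a bimodule over $\cc\otimes\cp$. For a complex $\Psi$ it is $X_\Psi(MY\otimes p,MY'\otimes p')$. For the object $\Omega$ of Proposition \ref{cut} it vanishes, by the definition of a null complex. Hence, in that proposition, $\Phi$ and $\Psi_\eps$ give isomorphic bimodules over $\cc\otimes\cp$.

\emph{Second step: construction of $\Phi_1$.} Let $\Psi$ resolve the rational module $(a,b)\mapsto\Q\cj(fa,fb)$ over $\Pi^{\op}\times\Pi$, and place its cells at $\infty\in\cl$. Omitting $K=S_\infty$ from the notation, we have
\[X_\Psi(Y,Y')=\RHom_\cj(f_!f^*\widehat Y,f_*f^*\widehat Y').\]
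The counit followed by the unit is a natural cocycle $\rho_Y\in X_\Psi(Y,Y)$. It defines a functor from $\per\Gamma^+$ to the gluing of $\cc$ with itself along $X_\Psi$. On morphisms this functor is the composition
\[\RHom_{\Gamma^+}(Y,Y')\to\RHom_\cj(\widehat Y,\widehat Y')\to N_\Psi:=\fib\big(\cc(Y,Y')^2\to X_\Psi(Y,Y')\big).\]

Let $Y$ and $Y'$ be simple. Identify the two copies of $\cc(Y,Y')$ with $\RHom(f_!f^*\widehat Y,\widehat Y')$ and $\RHom(\widehat Y,f_*f^*\widehat Y')$. Then the cone of the second arrow is $\RHom(Z,Z')[-1]$, where $Z$ is the fibre of the counit of $\widehat Y$ and $Z'$ is the cone of the unit of $\widehat Y'$. By Lemma \ref{skeleton}, the second arrow is a $(2m+1)$-equivalence. By Proposition \ref{simulation}, the composition is an $(m+3)$-equivalence.

Now $\RHom_{\Gamma^+}(Y,Y')$ has no cohomology above degree $m+1$, by Lemma \ref{cylinder}, and $\cc(Y,Y')$ has none above degree $m$. Hence
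\[H^{m+1}X_\Psi(Y,Y')\cong H^{m+2}N_\Psi=0.\]
This holds for every pattern, so $d^m:\Psi^m\to\Psi^{m+1}$ is regular by Lemma \ref{hodge}. At all points, the image of the idempotent $\eps=1-(d^m)^+d^m$ is the space of cocycles. Apply Proposition \ref{cut}, and let $\Phi_1$ be the resulting complex.

The map $X_\Psi(Y,Y')\to X_{\Psi_\eps}(Y,Y')$ is bijective on cohomology in degrees $\le m+1$, and its target has no cohomology above degree $m$. So $\RHom_{\Gamma^+}(Y,Y')\to N_{\Psi_\eps}$ is bijective on cohomology in degrees $\le m+1$, and neither side has cohomology above $m+1$. Thus the functor from $\per\Gamma^+$ to the gluing along $X_{\Psi_\eps}$ is fully faithful on simple modules, hence fully faithful.

Since $X_{\Psi_\eps}(Y,Y';S_\ell)=0$ for $\ell\neq\infty$, the natural map $K\to S_\infty\otimes K(\infty)$ gives
\[X_{\Psi_\eps}(Y,Y';h(p,p'))\cong X_{\Psi_\eps}(Y,Y')\otimes\Hom_L(p,p').\]
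So tensoring our functor with $\cp$ gives the functor in 1). The identity of $fv$ defines a cochain map $\sigma^{<m}\Psi\to(v,v,\infty)$ taking $\rho_Y$ to the identity. The last assertion of Proposition \ref{cut}, applied to all $v$ at once, gives the maps $\eta_v$.

\emph{Third step: construction of $\Phi_2$.} Put $F=f^{\op}\times f\times1_\cl$, and let now $\Psi$ be a complex in non-negative degrees resolving $F^*\Theta^\wedge$. The counit $F_!F^*\Theta^\wedge\to\Theta^\wedge$ gives a cochain map $u:\Theta\to\Psi$ over $\cR$. Indecomposable projectives are external products, so Lemma \ref{skeleton} shows that $u$ is an $m$-equivalence at all points.

By Proposition \ref{simulation}, $\Theta$ is exact in degree $m+1$ at all points. As before, we get an idempotent $z$ of $\Theta^m$ in $\cR$, with $zd=d$, whose image at all points is the space of cocycles. Consider
\[\Theta^m\oplus\Theta^{m-1}\oplus\Psi^{m-2}\xrightarrow{\left(\begin{smallmatrix}1-z&d&0\\0&-u&d\end{smallmatrix}\right)}\Theta^m\oplus\Psi^{m-1}\xrightarrow{\ g=(uz,\ d)\ }\Psi^m.\]
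The composition vanishes in $\cR$. The sequence is exact at all points, because the cone of $u$ is exact there in degree $m-1$. So $g$ is regular. At all points, the image of the idempotent $\eps=gg^+$ is the sum of the coboundaries and of the image under $u$ of the cocycles of $\Theta^m$.

Apply Proposition \ref{cut}, and let $\Phi_2$ be the resulting complex. By Proposition \ref{simulation} we have a morphism of dg modules
\[(\Hom_\C(Y|_{\Gamma_1},Y'|_{\Gamma_2})\otimes K)(\Phi^+)\to X_\Psi(Y,Y';K)\to X_{\Psi_\eps}(Y,Y';K).\]
On simple modules it is bijective on $H^j$ for $j<m$. It is bijective on $H^m$ by the choice of $\eps$, since $H^m(u)$ is injective. Neither end has cohomology above degree $m$. So it is a quasi-isomorphism, and $K=h(p,p')$ gives 2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
The datum $\upsilon=(\Pi,\Pi,\Phi_1\oplus\Phi_2)$ is bounded. Let $\tau$ be any bounded datum. By Corollary \ref{sparse} we may assume that its complex is sparse, and we make it a pattern. By Lemma \ref{cylinder} it suffices to embed $\cb(\Gamma_1,\Gamma_2,\Phi^+)$. Using Proposition \ref{main}, define
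\[(Y_1,Y_2,\xi)\mapsto\big(MY,\,MY,\,(\rho_Y,\xi)\big),\qquad Y=(Y_1,Y_2)\in\cp^{\Gamma^+}.\]
The morphism complex between two objects of the image is the fibre of a map
\[\fib\big(\RHom(MY,MY')^2\to X_{\Phi_1}(MY,MY')\big)\longrightarrow X_{\Phi_2}(MY,MY').\]
By Proposition \ref{main} this map is
\[\RHom(Y_1,Y_1')\oplus\RHom(Y_2,Y_2')\to X_{\Phi^+}(Y_1,Y_2'),\qquad(g_1,g_2)\mapsto\xi'g_1-g_2\xi.\]
Its fibre is the morphism complex of $\cb(\Gamma_1,\Gamma_2,\Phi^+)$.
\end{proof}

From now on $\cu=\cb(\upsilon)$.

\begin{proof}[Proof of Theorem A]
The category $\cu$ is smooth, proper and non-zero, so it has the form $\per T$. The disjoint union of two copies of $\upsilon$ is a bounded datum, and its category is $\cu\times\cu$. Apply Theorem \ref{universal}.
\end{proof}

\begin{proof}[Proof of Corollary C]
1) Each of $\cu$ and $\cu\times\cu$ embeds in the other. They are inequivalent, since their numbers of indecomposable direct factors are finite and different.

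2) Replace $\cp$ by $\per L$ in the definition of $\cu$. We get a proper category which contains $\cu$, has a full exceptional collection and is defined over $\Q$. By Corollary \ref{embedding} it embeds in $\per\Lambda$, with $\Lambda$ the algebra of a directed category. By D.~Orlov's theorem \cite[Theorem 5.8]{Orl}, every proper dg category with a full exceptional collection embeds in the derived category of a smooth projective variety.

Iterating Theorem A gives copies $\cu_w\subseteq\cu$ of $\cu$, indexed by finite binary words, with $\cu_{w0}\times\cu_{w1}\subseteq\cu_w$. For a clopen subset $c$ of $\{0,1\}^{\mathbf N}$, let $\cu(c)$ be the product of the $\cu_w$ over the maximal cylinders $w$ in $c$. It is smooth and proper, hence admissible in both ambient categories. If $c\subseteq c'$, then $\cu(c)\subseteq\cu(c')$. If not, $c\setminus c'$ contains a cylinder $w$, and $\cu_w\subseteq\cu(c)$ is orthogonal to $\cu(c')$. So the countable atomless Boolean algebra embeds as an ordered set, and it contains every countable ordered set.
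\end{proof}

\section{Full exceptional collections}\label{exceptional}

The category $\cu$ is glued from $2|\Pi|$ copies of $\cp$. We will enlarge each of them to a copy of $\per L$. For this we need gluing functors which are invariant under a self-embedding of $\cu$.

\begin{lemma}\label{invariant}
There exist functors $\alpha_v,\beta_v:\cu\to\cp$, for $v\in\Pi$, and a fully faithful functor $\iota:\cu\to\cu$ which is not an equivalence, such that:
\begin{enumerate}[1)]
\item $\alpha_v(Y_1,0,0)=Y_1(v)$ and $\beta_v(0,Y_2,0)=Y_2(v)$;
\item $\alpha_v\iota\cong\alpha_v$ and $\beta_v\iota\cong\beta_v$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{First step: the functors.} A \emph{probe} with label $\zeta$ in a pattern is a cell $y_\zeta$ of degree $0$ at a position $(a_\zeta,b_\zeta,\infty)$, such that:
\begin{enumerate}[i)]
\item no non-zero coefficient of the differential involves $y_\zeta$;
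\item $a_\zeta$ is isolated in $\Pi_1$ and $b_\zeta$ is isolated in $\Pi_2$;
\item $a_\zeta$, $b_\zeta$, $y_\zeta$ all have label $\zeta$, and they appear in this order in the total order.
\end{enumerate}
The $\Pi$-modules $MS_{a_\zeta}$ and $MS_{y_\zeta}$ depend only on $\zeta$, and not on the pattern. Choose Galois orbits $\mu_v,\mu'_v\subseteq\mu$ for $v\in\Pi$, all distinct, and put
\[R_v=\bigoplus_{\zeta\in\mu_v}MS_{a_\zeta},\qquad R'_v=\bigoplus_{\zeta\in\mu'_v}MS_{y_\zeta}.\]
Since $\cp$ is smooth and proper, there are functors $D_v,D'_v:\cp^\Pi\to\cp$ with
\begin{equation}\label{decoders}
\RHom(p,D_vZ)=X_{\Phi_2}(R_v\otimes p,Z),\qquad\RHom(D'_vZ,p)=X_{\Phi_2}(Z,R'_v\otimes p).
\end{equation}
By Lemma \ref{mechanism}.4), the modules $R_v$ and $R'_v$ are defined over $\Q$. So the right sides of \eqref{decoders} are the bimodules of complexes $\Omega_v$ over $\{*\}\times\Pi\times\cl$ and $\Omega'_v$ over $\Pi^{\op}\times\{*\}\times\cl$, both in degrees $[0,m]$.

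For an object $Y=(Y_1,Y_2,\xi)$ of $\cu$, the map $\eta_v$ applied to the first component of $\xi$ is a natural morphism $\eta_v\xi:Y_1(v)\to Y_2(v)$. Define
\[\alpha_vY=\fib(\eta_v\xi)\oplus D_vY_2,\qquad\beta_vY=\cone(\eta_v\xi)\oplus D'_vY_1.\]
Assertion 1) is clear.

\emph{Second step: we enlarge $\upsilon$ so that these functors become evaluations.} Adjoin to the first poset a minimal element $w_v$ immediately below $v$. Add the complex $\Omega_v$, with $*=w_v$. Add also a cell of degree $1$ at $(w_v,v,\infty)$, which receives the differential given by $\eta_v$ and the relation $w_v<v$. The new category is that of triples $(Y,\,p,\,p\to\alpha_vY)$ with $Y\in\cu$ and $p\in\cp$, where $p$ is the value at $w_v$. The triples whose morphism is invertible form a full subcategory equivalent to $\cu$.

Next adjoin to the second poset an isolated element $b_v$, and add a cell of degree $0$ at $(w_v,b_v,\infty)$. This adds an object $p'$ and a morphism $p\to p'$, which we again require to be invertible.

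Dually, adjoin to the second poset a maximal element $w'_v$ immediately above $v$, with the complex $\Omega'_v$ and a cell of degree $1$ at $(v,w'_v,\infty)$. Then adjoin to the first poset an isolated element $a_v$, with a cell of degree $0$ at $(a_v,w'_v,\infty)$.

Do this for all $v$. The depths grow by at most one and the sizes of the sets ${\downarrow}a$ at most double, so the new datum is bounded. The category $\cu$ embeds in its category, and the image of $Y$ has the value $\alpha_vY$ at $b_v$ and the value $\beta_vY$ at $a_v$.

\emph{Third step: the embedding.} Add a probe for each label in the chosen orbits. For one $\zeta\in\mu_v$ take $b_\zeta=b_v$, and for one $\zeta\in\mu'_v$ take $a_\zeta=a_v$. Let all the other $a_\zeta$ and $b_\zeta$ be new isolated elements. Call the resulting bounded datum $\tau$. Every probe has at least one end at a new element. So extension by zero gives a fully faithful functor $\cu\to\cb(\tau)$, which is not essentially surjective.

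Apply Corollary \ref{sparse} to the complement of the probes, and make $\tau$ a pattern in which the probes have their prescribed labels and order. Let $\iota$ be the composition of $\cu\to\cb(\tau)$ with the embedding of Theorem \ref{universal}. Then $\iota Y=(MY^+,MY^+,(\rho_{Y^+},\xi^+))$, where $Y^+\in\cp^{\Gamma^+}$ and $\xi^+$ depend functorially on $Y$. The morphism $\eta_v(\rho_{Y^+})$ is invertible. So $\alpha_v\iota Y=D_vMY^+$ and $\beta_v\iota Y=D'_vMY^+$. By \eqref{decoders} and Proposition \ref{main}.2), naturally in $Y$,
\[D_vMY^+\cong\bigoplus_{\zeta\in\mu_v}Y^+(b_\zeta)=\alpha_vY,\qquad D'_vMY^+\cong\bigoplus_{\zeta\in\mu'_v}Y^+(a_\zeta)=\beta_vY.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\cp^\perp$ and ${}^\perp\cp$ be the orthogonals of $\cp$ in $\per L$. Let $\cw$ be the dg category formed by $\cu$ and, for each $v\in\Pi$, a copy $\cp^\perp_v$ of $\cp^\perp$ and a copy ${}^\perp\cp_v$ of ${}^\perp\cp$. For $Y\in\cu$, $q\in\cp^\perp_v$ and $q'\in{}^\perp\cp_v$, put
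\[\cw(q,Y)=\RHom_L(q,\alpha_vY),\qquad\cw(Y,q')=\RHom_L(\beta_vY,q').\]
All other morphism complexes between different pieces are zero. The category $\cw$ is proper.

By Lemma \ref{invariant}.1), the category $\cp^\perp_v$ and the objects $(S_v\otimes p,0,0)$, $p\in\cp$, generate a copy of $\per L$ in $\per\cw$. So do ${}^\perp\cp_v$ and the objects $(0,S_v\otimes p,0)$. There are no morphisms from copies of the second kind to copies of the first kind. Within one kind, there are none from the copy at $v$ to the copy at $v'$ unless $v\le v'$. Together the copies generate $\per\cw$. Hence $\per\cw$ has a full exceptional collection. It is therefore of the form $\per A$, with $A$ smooth and proper.

By Lemma \ref{invariant}.2), the functor $\iota$ and the identities of the other pieces define a fully faithful endofunctor of $\per\cw$. The functor $\per\cw\to\cu$ which kills the other pieces is essentially surjective, and it takes the image of this endofunctor into $\iota\cu\ne\cu$. So the endofunctor is not an equivalence. Its image is admissible, with non-zero orthogonal $\per A'$. This semiorthogonal decomposition of $\per A$ extends to the required recollement of $\cd A$.
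\end{proof}

\end{document}
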